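\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{clm}[prop]{Claim}
\theoremstyle{definition}
\newtheorem{df}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\tE}{\widetilde{E}}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\title{Closed geodesics on manifolds with locally convex ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

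\begin{document}

\begin{abstract}
Chambers, Liokumovich, Nabutovsky and Rotman conjectured that a complete non-compact Riemannian manifold with locally convex ends carries a closed geodesic. Using a penalized energy functional, we prove the conjecture in dimension three. In higher dimensions we prove it for every manifold that is not aspherical or has a cusp, and we show that the fundamental group of a counterexample would be partitioned by the conjugates of finitely many finitely generated subgroups of infinite index. We also find infinitely many closed geodesics on $\R^n$ with a convex cusp.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

This paper is about the existence of closed geodesics, always assumed non-constant, on complete non-compact Riemannian manifolds. On a closed manifold there is one by the theorem of Lyusternik and Fet. Without compactness there may be none, because a loop can move off to infinity while it is being shortened. Surfaces were treated by Thorbergsson~\cite{Th} and Bangert~\cite{Ba}; in particular, a complete surface of finite area has closed geodesics. Bangert asked whether finite volume suffices in every dimension, see~\cite{BM}. A central step in dimension two is to cut off the ends along locally convex curves, which leads to the following notion.

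\begin{df}\label{df:ends}
A complete, connected, non-compact Riemannian manifold $M$ of dimension $n\geq2$ has \emph{locally convex ends} if there is a compact connected $n$-dimensional submanifold $W\subset M$, with bicollared boundary of class $C^0$, such that $E:=M\setminus\Int W$ has the following properties.
\begin{itemize}
\item The components $E_1,\dots,E_k$ of $E$, which we call the \emph{ends}, are non-compact.
\item For some $\rho>0$, every geodesic segment of length less than $\rho$ with endpoints in $E$ lies in $E$.
\end{itemize}
\end{df}

Thus the core $W$ is concave, and curve shortening tends to push loops out of it. Chambers, Liokumovich, Nabutovsky and Rotman~\cite{CLNR} showed that such a manifold contains a \emph{geodesic flower}, that is, a finite collection of geodesic loops at one point whose unit tangent vectors there sum to zero. Beach~\cite{Be} has recently studied the length of the shortest flower when the volume is finite. The conjecture of~\cite{CLNR} is that the flower can be replaced by a closed geodesic.

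\medskip
\noindent\textbf{Conjecture.} \emph{Every manifold with locally convex ends has a closed geodesic.}
\medskip

The best result known to us is due to Dey~\cite{De}. He proved the conjecture when $E$ is connected and, in addition, either $\pi_1(E)\to\pi_1(M)$ is onto or the conjugates of its image do not cover $\pi_1(M)$.

Our starting point is the penalization method of Benci and Giannoni~\cite{BeG}, in the form used by Gong~\cite{Go} for magnetic geodesics; see also~\cite{AM}. One adds to the action a proper function of the base point of the loop. This restores compactness, at the price of creating critical points which are not closed orbits. In those papers, hypotheses on the geometry at infinity bound the Morse index of the spurious critical points, so that homology of high degree has to be carried by genuine ones. We have no such hypotheses. Instead, we place all spurious critical points in a subspace which, by convexity, is invariant under the gradient flow, and we work relative to that subspace.

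\subsection{Main results}
Let $X$ be the universal cover of $M$, let $G=\pi_1(M)$ be its group of deck transformations, and let $\tE\subset X$ be the preimage of $E$. Let $Y$ be a component of $\tE$, with intrinsic distance $d_Y$ and stabilizer $P_Y\subset G$. We call $P_Y$ \emph{undistorted in $Y$} if it is finitely generated and its word length satisfies
\[
|a|\leq C\,d_Y(o,ao)+C\qquad\forall a\in P_Y
\]
for some $o\in Y$ and $C>0$. The \emph{stable length} of $a$ is $\lim_{m\to\infty}|a^m|/m$. We first determine what a counterexample would look like.

\begin{thm}\label{thm:1}
Suppose that $M$ has locally convex ends and no closed geodesic. Then:
\begin{itemize}
\item[{\rm(i)}] $M$ and all $E_i$ are aspherical, and each $\pi_1(E_i)$ injects into $G$ as an infinite subgroup of infinite index;
\item[{\rm(ii)}] every $g\in G\setminus\{1\}$ preserves exactly one component of $\tE$;
\item[{\rm(iii)}] $P_Y$ is undistorted in $Y$, for every component $Y$ of $\tE$;
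\item[{\rm(iv)}] if $E_i$ has finite volume, then $\pi_1(E_i)$ has non-trivial elements of arbitrarily small stable length.
\end{itemize}
\end{thm}

We call the end $E_i$ a \emph{cusp} if there are a closed Riemannian manifold $\Sigma$ and mutually homotopic homotopy equivalences $\Sigma\to E_i$ whose Lipschitz constants tend to zero. An example is $[0,\infty)\times\Sigma$ with a metric $dr^2+g_r$, where $g_r$ decreases uniformly to $0$. The main result is the following.

\begin{thm}\label{thm:2}
A manifold $M$ with locally convex ends has a closed geodesic under each of the following assumptions:
\begin{itemize}
\item[{\rm(A)}] $\dim M=3$;
\item[{\rm(B)}] $M$, or one of its ends, is not aspherical;
\item[{\rm(C)}] $\pi_1(M)$ is virtually solvable, or has a non-trivial abelian normal subgroup;
\item[{\rm(D)}] one of the ends is a cusp;
\item[{\rm(E)}] one of the ends has finite volume and a word-hyperbolic or {\rm CAT(0)} fundamental group.
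\end{itemize}
\end{thm}

\begin{rmk}
The number of ends is arbitrary, and no curvature condition is imposed. In the setting of Definition~\ref{df:ends}, the two cases of Dey's theorem follow from (i) and (ii). Already $N\times\R$, with $N$ closed and simply connected, is covered by (B) but not by~\cite{De}. Case (A) answers Bangert's question for three-manifolds with locally convex ends.
\end{rmk}

As in~\cite{Go}, one obtains multiplicity by combining penalization with estimates for the index of iterates. The next theorem is a higher-dimensional relative of Bangert's result on planes of finite area. The free loop space is contractible here, so the criteria of~\cite{BeG,AM,Go} do not apply.

\begin{thm}\label{thm:3}
Let $M$ be $\R^n$, $n\geq3$, with a complete metric. Suppose that $M$ is exhausted by smooth closed balls $W_j\subset\Int W_{j+1}$, each satisfying Definition~\ref{df:ends}, and that there are diffeomorphisms $S^{n-1}\to\pa W_j$ whose Lipschitz constants tend to zero. Then $M$ has infinitely many geometrically distinct closed geodesics.
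\end{thm}

Let us describe the proofs. If there is no closed geodesic, penalization shows that the free loop space is weakly equivalent to the subspace of loops that are constant or lie in an end. On this subspace, cohomology classes coming from different components of $\tE$ have zero cup product. On the full loop space, their product is detected by loops that visit both components. This tension forces asphericity. To prove (iii), we construct a locally minimizing closed geodesic which makes two long excursions into the ends. In dimension three, (i) and (ii) are then shown to be incompatible with the absence of closed geodesics, by means of the loop theorem and finite covers.

We do not prove the conjecture in full for $n\geq4$. What remains is the case of aspherical manifolds satisfying (i)--(iv), and we know of no manifold that satisfies even (i) and (ii). A group-theoretic obstacle of a similar kind appears in the problem of closed geodesics on compact orbifolds, see~\cite{LZ}.

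\section{Preliminaries}\label{sec:2}

\subsection{The loop spaces}
We write $\La Z$ and $\Om Z$ for the spaces of continuous free and based loops in $Z$, and we identify $Z$ with the constant loops. Put
\[
\A:=\La E\cup M\subset\La M.
\]
Let $E^+$ be an open collar neighborhood of $E$ in $M$. The sets $\La E\cup E^+$ and $M\setminus E$ form an open cover of $\A$, so excision gives $H_*(M,E)\cong H_*(\A,\La E)$. Hence $\{M,\La E\}$ is an excisive couple, and inclusion induces an isomorphism
\begin{equation}\label{e:exc}
H_*(\La E,E)\cong H_*(\A,M).
\end{equation}
The same holds for $(X,\tE)$ in place of $(M,E)$.

The following lemma is proved in the Appendix. Its coefficients lie in a field $\K$.

\begin{lem}\label{lem:loop}
Let $Z'\subset Z$ be a pair of simply connected spaces of CW type. Suppose that $H_*(Z,Z')\neq0$, and let $m\geq2$ be the least degree in which it is non-zero. Then $H_i(\Om Z,\Om Z')=0$ for $i<m-1$, while $H_{m-1}(\Om Z,\Om Z')$ is non-zero and injects into $H_{m-1}(\La Z,\La Z')$.
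\end{lem}

\subsection{The penalized functional}\label{sub:pen}
Consider a compact family of loops in $M$. Replacing short arcs by geodesic chords deforms it into a family of geodesic polygons with vertices at the times $i/N$. By Definition~\ref{df:ends}, this deformation preserves $\A$. The energies $\int_0^1|\dot\ga|^2dt$ of the polygons are bounded by some $a>0$. If the original loops had energy at most $a$, the same bound applies.

Choose a smooth proper function $f:M\to[0,\infty)$ which vanishes at the base points of the family and on the $(\sqrt a+1)$-neighborhood of $W$. Let $K$ be the closed $(\sqrt a+1)$-neighborhood of $\{f\leq a\}$, a compact set. Let $r\in(0,\min\{\rho,1\})$ be smaller than the injectivity radius on $K$. After subdividing the polygons we may assume that $a/N<r^2$. For $x=(x_i)_{i\in\Z/N}\in M^N$ put
\[
S(x):=N\sum_i d(x_i,x_{i+1})^2+f(x_0),\qquad \B:=\{S\leq a\}.
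\]
The set $\B$ is compact and $S$ is smooth near it. We identify points of $\B$ with geodesic polygons, so that $\B\subset\La M$ contains the given family. Note that $\B\cap\La E=\B\cap E^N$.

The negative gradient flow of $S$ is given by
\begin{equation}\label{e:flow}
\dot x_i=2N\big(\exp_{x_i}^{-1}x_{i-1}+\exp_{x_i}^{-1}x_{i+1}\big)-\delta_{i0}\nabla f(x_0).
\end{equation}
On $\B$ it exists for all positive times. Fix $\eps>0$ with $2\eps<\min\{r^2,a\}$ and set
\[
\B_0:=\B\cap\big(E^N\cup\{S\leq\eps\}\big).
\]

\begin{lem}\label{lem:inv}
The sets $\B\cap\A$ and $\B_0$ are forward invariant. Every critical point of $S$ in $\B$ either is a closed geodesic or lies in the interior of $\B_0$ relative to $\B$.
\end{lem}

\begin{proof}
Let $x\in\B\cap E^N$ and suppose $x_i\in\pa E$. Then $\nabla f(x_i)=0$. Put $v_\pm=\exp_{x_i}^{-1}x_{i\pm1}$. For small $t>0$ the points $\exp_{x_i}(2tv_\pm)$ lie in $E$, and hence so does their midpoint, which is $\exp_{x_i}(t(v_++v_-)+o(t))$. Thus the vector field~\eqref{e:flow} is subtangent to the closed set $E^N$. By Nagumo's criterion~\cite{Br}, a closed set is forward invariant under a subtangent Lipschitz vector field. So $\B\cap E^N$ and $\B_0$ are forward invariant. A constant loop outside $E$ lies in $W$ and is stationary, so $\B\cap\A$ is forward invariant too.

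Let $x\in\B$ be critical. If $x_0\in\supp f$, the polygon misses $W$, because its length is at most $\sqrt a$. Then $x\in(\Int E)^N$. If $x_0\notin\supp f$, then by~\eqref{e:flow} the polygon is a closed geodesic or a constant. A constant either lies in $(\Int E)^N$ or has $S=0$.
\end{proof}

Choose a continuous $\chi:\R\to[0,1]$ equal to $1$ on $[0,\eps]$ and to $0$ on $[2\eps,\infty)$. Define $R_\tau:\B\to\La M$, $\tau\in[0,1]$, by $R_\tau\ga=\ga$ if $S(\ga)\geq2\eps$, and otherwise by
\[
(R_\tau\ga)(t)=\exp_{\ga(0)}\Big(\big(1-\tau\chi(S(\ga))\big)\exp^{-1}_{\ga(0)}\ga(t)\Big).
\]
Then $R_0$ is the inclusion, and local convexity gives
\begin{equation}\label{e:R}
R_\tau(\B\cap\A)\subset\A,\qquad R_1(\B_0)\subset\A.
\end{equation}

\section{Morse theory relative to the ends}\label{sec:3}

\begin{prop}\label{prop:we}
If $M$ has no closed geodesic, then the inclusion $\A\to\La M$ is a weak homotopy equivalence.
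\end{prop}

\begin{proof}
Take a map $(D^q,S^{q-1})\to(\La M,\A)$, $q\geq0$, and deform it into $(\B,\B\cap\A)$ as in Section~\ref{sub:pen}. Each trajectory in $\B$ accumulates at critical points. By Lemma~\ref{lem:inv} it therefore enters the interior of $\B_0$, and afterwards it stays in $\B_0$. By compactness, the flow carries all of $\B$ into $\B_0$ in finite time. We then apply $R_\tau$. By Lemma~\ref{lem:inv} and~\eqref{e:R}, we have deformed the given map into $\A$ through maps of pairs.
\end{proof}

For a closed geodesic $\ga$, let $m^*(\ga)$ be the maximal dimension of a subspace on which the Hessian of the energy is negative semidefinite.

\begin{prop}\label{prop:index}
Suppose that $M$ has finitely many geometrically distinct closed geodesics, none of them contained in $E$. If a non-zero class in $H_q(\La M,\A;\K)$ is represented by loops of energy at most $L^2$, then there is a closed geodesic $\ga$, possibly iterated, of length at most $L$ with $m^*(\ga)\geq q$.
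\end{prop}

\begin{proof}
Choose $a>L^2$ so that no closed geodesic has energy in $(L^2,a]$. The class comes from $H_q(\B,\B\cap\A)$. By~\eqref{e:R}, the map from this group to $H_q(\La M,\A)$ factors through $H_q(\B,\B_0)$, which is therefore non-zero.

The closed geodesics in $\B$ form finitely many circles in the open set $\{S<a\}\setminus\B_0$. Following Marino and Prodi~\cite{MP}, make a $C^2$-small perturbation $S'$ of $S$, supported near these circles, whose critical points there are non-degenerate. By continuity of the Hessian, each has index at most $m^*(\ga)$, where $\ga$ is the nearby closed geodesic.

The set $\B_0$ is still forward invariant and contains all other critical points in its relative interior. Hence the usual deformations~\cite[\S3]{Mi} apply to the filtration $\B_0\cup\{S'\leq t\}$, $\eps\leq t\leq a$. Its weak homotopy type changes only at the levels of the non-degenerate critical points, where cells of dimension equal to their indices are attached. One of these indices must be $q$.
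\end{proof}

\section{Manifolds without closed geodesics}\label{sec:4}

Throughout this section $M$ has locally convex ends and no closed geodesic. The letter $Y$ denotes a component of $\tE$.

\subsection{Asphericity}

\begin{lem}\label{lem:lift}
Every $g\in G\setminus\{1\}$ preserves exactly one $Y$. Every $Y$ is simply connected, and the inclusions induce an isomorphism
\begin{equation}\label{e:sum}
\bigoplus_YH_*(\La Y,Y)\cong H_*(\La X,X).
\end{equation}
\end{lem}

\begin{proof}
Let $\La_gX$ be the space of paths $c:[0,1]\to X$ with $c(1)=gc(0)$. It is path connected, and $\bigsqcup_g\La_gX\to\La M$ is a covering. By Proposition~\ref{prop:we}, the preimage of $\A$ in $\La_gX$ is weakly equivalent to $\La_gX$.

For $g\neq1$, this preimage is the disjoint union of the non-empty spaces $\La_gY$, taken over those $Y$ with $gY=Y$. So there is exactly one such $Y$. For $g=1$, the preimage is $\La\tE\cup X$, and~\eqref{e:sum} follows from~\eqref{e:exc}. In degree zero, \eqref{e:sum} says that every loop in $Y$ is contractible in $Y$.
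\end{proof}

\begin{lem}\label{lem:one}
For each field $\K$, at most one $Y$ fails to be $\K$-acyclic.
\end{lem}

\begin{proof}
Suppose that $Y_1\neq Y_2$ are not acyclic, and let $p_j\geq2$ be the least degree in which the reduced homology of $Y_j$ is non-zero. Apply Lemma~\ref{lem:loop} to $(Y_j,\mathrm{pt})$. The reduced homology of $\Om Y_j$ begins in degree $p_j-1$, and there is a class $\xi_j\in H^{p_j-1}(\La Y_j)$ whose restriction $\bar\xi_j$ to $\Om Y_j$ is non-zero. Since $H^{p_j-1}(Y_j)=0$, the class $\xi_j$ comes from $H^{p_j-1}(\La Y_j,Y_j)$.

By~\eqref{e:sum}, restriction is a multiplicative isomorphism
\[
H^*(\La X,X)\cong\prod_YH^*(\La Y,Y).
\]
Let $\eta_j$ be the class with component $\xi_j$ at $Y_j$ and zero elsewhere. Then $\eta_1\smile\eta_2=0$.

On the other hand, join the base points of $Y_1$ and $Y_2$ by a path $c$ in $X$, and define
\[
\mu:\Om Y_1\times\Om Y_2\to\La X,\qquad \mu(\alpha,\beta)=\alpha*c*\beta*c^{-1}.
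\]
The restriction of $\mu$ to either factor is homotopic to the inclusion. The mixed K\"unneth terms of the product begin in degree $p_1+p_2-2$, which exceeds both $p_1-1$ and $p_2-1$. Therefore $\mu^*\eta_1=\bar\xi_1\times1$ and $\mu^*\eta_2=1\times\bar\xi_2$. It follows that
\[
\mu^*(\eta_1\smile\eta_2)=\bar\xi_1\times\bar\xi_2\neq0,
\]
a contradiction.
\end{proof}

\begin{prop}\label{prop:asph}
The spaces $X$ and $Y$ are contractible, and no $Y$ is $G$-invariant.
\end{prop}

\begin{proof}
Fix a field $\K$, and let $Y_0$ be any component such that all the others are $\K$-acyclic. One exists by Lemma~\ref{lem:one}. A simply connected acyclic space has acyclic loop spaces. So~\eqref{e:sum} reduces to $H_*(\La Y_0,Y_0)\cong H_*(\La X,X)$, and this gives
\[
H_*(X,Y_0)\cong H_*(\La X,\La Y_0).
\]
If the left side were non-zero, Lemma~\ref{lem:loop} would show that the right side begins in a lower degree. Hence
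\begin{equation}\label{e:acyc}
H_*(X,Y_0;\K)=0.
\end{equation}

We claim that $Y_0$ is not $G$-invariant. Suppose it is, say $Y_0/G=E_1$. By~\eqref{e:acyc}, the singular chain complex of $(X,Y_0)$ is an acyclic complex of free $\K G$-modules, and so is contractible. Thus $H_*(M,E_1;\K^w)=0$, where $\K^w$ is the orientation system of $M$. By Lemma~\ref{lem:lift}, all other components of $\tE$ have trivial stabilizer, so the $E_i$ with $i\neq1$ are simply connected and acyclic. As $n\geq2$, the outer terms of the exact sequence
\[
H_n(M,E_1;\K^w)\to H_n(M,E;\K^w)\to H_{n-1}(E,E_1;\K^w)
\]
vanish. But the middle term is $H_n(W,\pa W;\K^w)=\K$. This proves the claim.

If $Y_0$ were not acyclic, it would be the only such component, and hence $G$-invariant. So every $Y$ is acyclic, and by~\eqref{e:acyc} so is $X$. In particular, the claim applies to every $Y$. Finally, a simply connected manifold which is acyclic over all fields is contractible.
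\end{proof}

\subsection{Two long excursions}

\begin{prop}\label{prop:dist}
For every $Y$, the group $P_Y$ is undistorted in $Y$.
\end{prop}

\begin{proof}
Suppose that $P:=P_Y$ is not undistorted. By Proposition~\ref{prop:asph} there is a translate $Y'=hY\neq Y$. Its stabilizer $P'$ is not undistorted in $Y'$ either, and $P\cap P'=\{1\}$ by Lemma~\ref{lem:lift}. By local convexity, $d_Y$ agrees locally with the distance $d$ of $X$. Consequently any two points of $Y$ are joined by a $d_Y$-shortest path, and this path is a geodesic of $X$. We proceed in three steps.

\smallskip
\noindent\textbf{Step 1.} For every $L$, the set
\[
Z_L:=\{(x,x')\in\pa Y\times\pa Y'\mid d(x,x')\leq L\}
\]
is compact. Indeed, write $x=py$ and $x'=p'y'$ with $p\in P$, $p'\in P'$ and $y,y'$ in fixed compact sets. Then $p^{-1}p'$ lies in a finite subset of $G$. Since $P\cap P'=\{1\}$, it determines $p$ and $p'$.

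In particular, $d$ attains its minimum $\ell>0$ on $\pa Y\times\pa Y'$, say at $(o,o')$. Put $\|a\|=d_Y(o,ao)$ for $a\in P$, and $\|a'\|=d_{Y'}(o',a'o')$ for $a'\in P'$. Choose $D$ so that $\pa Y$ lies within $d_Y$-distance $D$ of $Po$, and likewise for $Y'$. Fix
\[
L:=\ell+4D+3.
\]

\smallskip
\noindent\textbf{Step 2.} There is $a\in P$ such that
\begin{equation}\label{e:slide}
d_Y(x_2,ax_1)\geq\|a\|-2D-1\geq1
\end{equation}
for all $x_1,x_2$ in the projection of $Z_L$ to $\pa Y$.

By Step 1, this projection lies within $d_Y$-distance $D$ of $Qo$ for a finite symmetric set $Q\subset P$. By the triangle inequality, it suffices to find $a$ with $\|a\|>2D+2$ and $\|sat\|\geq\|a\|-1$ for all $s,t\in Q$. Suppose there is none. Then every element outside the finite set $Q_0=\{\|\cdot\|\leq2D+2\}$ can be shortened by more than $1$ by multiplying on both sides by elements of $Q$. Iterating, we write any $a\in P$ as a word of length at most $2\|a\|+3$ in $Q\cup Q_0$. Thus $P$ is undistorted, contrary to our assumption.

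Choose $a'\in P'$ with the property corresponding to~\eqref{e:slide}.

\smallskip
\noindent\textbf{Step 3.} On $Z_L\times Z_L$ consider the continuous function
\[
F\big((x_1,x_1'),(x_2,x_2')\big)=d(x_1,x_1')+d_{Y'}(x_1',a'x_2')+d(x_2',x_2)+d_Y(x_2,ax_1),
\]
and take a minimum point. Its value is at most $F((o,o'),(o,o'))=2\ell+\|a\|+\|a'\|$. By~\eqref{e:slide}, the first and third terms add up to at most $2\ell+4D+2$. Each is at least $\ell$, so
\begin{equation}\label{e:int}
d(x_j,x_j')\leq L-1,\qquad j=1,2.
\end{equation}
Realize the four terms of $F$ by geodesic segments, all of positive length. They project to a closed broken geodesic in $M$. We show that it has no corner at the image of $x_1$; the other three vertices are treated in the same way.

Translate the fourth segment by $a^{-1}$, so that it lies in $Y$ and ends at $x_1$. Take a point $y$ on it, and a point $z$ on the first segment, both at a small distance $\delta<1$ from $x_1$. Let $\sigma$ be the path which follows the shortest geodesic from $y$ to $z$ and then the first segment from $z$ to $x_1'$. If there is a corner at $x_1$, then
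\[
\operatorname{length}(\sigma)<\delta+d(x_1,x_1').
\]
The path $\sigma$ starts in $Y$ and ends outside $Y$. Its maximal initial piece in $Y$ therefore ends at a point $\bar x\in\pa Y$. By~\eqref{e:int} we have $(\bar x,x_1')\in Z_L$, and replacing $x_1$ by $\bar x$ strictly decreases $F$. This is impossible.

We have found a closed geodesic in $M$, a contradiction.
\end{proof}

\section{Proofs of the main theorems}\label{sec:5}

\subsection{Proof of Theorem~\ref{thm:1}}
Lemma~\ref{lem:lift} gives (ii), and Proposition~\ref{prop:dist} gives (iii). Proposition~\ref{prop:asph} shows that $M$ and the $E_i$ are aspherical and that $\pi_1(E_i)$ injects into $G$. Since $E_i$ is connected and non-compact, we have $H_n(E_i,\pa E_i;\Z_2)=0$. Therefore
\begin{equation}\label{e:bd}
H_{n-1}(\pa E_i;\Z_2)\to H_{n-1}(E_i;\Z_2)\quad\text{is injective}.
\end{equation}
Hence $\pi_1(E_i)\neq1$. The group $G$ acts freely on a contractible manifold, so it is torsion-free, and $\pi_1(E_i)$ is infinite. If some $P_Y$ had finite index, its normal core would be non-trivial and would preserve all translates of $Y$. There are at least two of these, which contradicts (ii). This proves (i).

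For (iv) we use Gromov's systolic inequality~\cite{Gr} in the following form. If $\Sigma$ is a closed Riemannian manifold of dimension $n-1$ and a map from $\Sigma$ to an aspherical space is non-zero on the mod $2$ fundamental class, then $\Sigma$ contains a loop of length at most $C_n\operatorname{vol}(\Sigma)^{1/(n-1)}$ whose image is not contractible.

Suppose that $E_i$ has finite volume. Applying the coarea formula to a smooth proper Lipschitz function, we find closed hypersurfaces in $E_i$ of arbitrarily small volume which are homologous mod $2$ to $\pa E_i$. By~\eqref{e:bd}, each has a component which is non-zero in $H_{n-1}(E_i;\Z_2)$. Let $Y$ cover $E_i$. For every $\delta>0$ we obtain $a\in P_Y\setminus\{1\}$ and $y\in Y$ with $d_Y(y,ay)\leq\delta$. Then $d_Y(o,a^mo)\leq2d_Y(o,y)+m\delta$. By (iii), the stable length of $a$ is at most $C\delta$. \qed

\subsection{Proof of Theorem~\ref{thm:2}}
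Assume that $M$ has no closed geodesic, so that Theorem~\ref{thm:1} applies. Case (B) contradicts (i).

In case (C), the group $G$ is infinite by (i). An infinite virtually solvable group has a non-trivial abelian normal subgroup, so we may assume that $G$ has such a subgroup $G_0$. By (ii), commuting non-trivial elements preserve the same component of $\tE$. So $G_0$ preserves exactly one component. As $G_0$ is normal, this component is $G$-invariant, which contradicts (i).

In case (D), let $Y$ cover the cusp and fix a finite generating set of $P_Y$. Lifting the homotopic maps in the definition of a cusp, we find for every $\delta>0$ a point $y\in Y$ which each generator moves by at most $\delta$. Then $d_Y(o,ao)\leq2d_Y(o,y)+\delta|a|$ for all $a\in P_Y$. Since $P_Y$ is infinite, this contradicts (iii) for small $\delta$.

In a word-hyperbolic or CAT(0) group, the stable lengths of the elements of infinite order are bounded away from zero, see~\cite{BH}. Since $G$ is torsion-free, case (E) contradicts (iv).

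It remains to treat case (A). If $M$ is not orientable, pass to its orientation cover and replace $W$ by a component of its preimage. Definition~\ref{df:ends} still holds. So we may assume that $M$ is orientable. We triangulate $M$ with $\pa W$ as a subcomplex. By (i) and~\eqref{e:bd}, no component of $\pa W$ is a sphere. We will use two standard facts, for which see~\cite{He}: the loop theorem, and the fact that for a compact orientable three-manifold $W'$,
\begin{equation}\label{e:half}
\operatorname{rank}\big(H_1(\pa W';\Q)\to H_1(W';\Q)\big)=\sum_{\Sigma\subset\pa W'}\operatorname{genus}(\Sigma).
\end{equation}

\begin{clm}\label{clm:inc}
Every component $\Sigma$ of $\pa W$ is $\pi_1$-injective in $M$.
\end{clm}

\begin{proof}
Let $E_i$ contain $\Sigma$. By (i) it is enough to prove injectivity in $E_i$. If this fails, the loop theorem gives a properly embedded disc $\Delta\subset E_i$ whose boundary is essential in $\Sigma$. We show that there is a non-trivial free homotopy class in $E_i$ all of whose loops meet $\Delta$.

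If $\Delta$ does not separate $E_i$, take a loop which crosses it once. If $\Delta$ separates, then each of the two pieces has a closed boundary surface of positive genus. Two curves on this surface which cross once cannot both be null-homologous in the piece. So neither piece is simply connected, and $\Delta$ splits $\pi_1(E_i)$ as a non-trivial free product. Take a product of non-trivial elements of the two factors.

Since $\Delta$ is compact and $E_i$ is complete, the Arzel\`a--Ascoli theorem gives a shortest loop of $E_i$ in this class. By local convexity it is a closed geodesic, a contradiction.
\end{proof}

By Claim~\ref{clm:inc} and van Kampen's theorem, $\Gamma:=\pi_1(W)$ injects into $G$. It is the stabilizer of a component $V\subset X$ of the preimage of $W$, and $V$ is the universal cover of $W$. The lifts of $\pa W$ are planes, and their dual graph in $X$ is a tree. The Mayer--Vietoris sequence gives $H_2(V)=0$. Hence $\pi_2(W)=0$, and $W$ is irreducible by the Poincar\'e conjecture, proved by Perelman.

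\begin{clm}\label{clm:per}
Every $g\in\Gamma\setminus\{1\}$ preserves exactly one component of $\pa V$. For each component $\Sigma$ of $\pa W$, the subgroup $\pi_1(\Sigma)$ has infinite index in $\Gamma$.
\end{clm}

\begin{proof}
In the dual tree, $g$ fixes the vertex $V$ and, by (ii), exactly one vertex $Y$. So it fixes the first edge of the path from $V$ to $Y$. Distinct edges at $V$ lead to distinct components of $\tE$, so $g$ fixes no other edge at $V$.

Suppose that the stabilizer of some boundary plane of $V$ has finite index in $\Gamma$. It then meets the infinite stabilizer of every other boundary plane non-trivially. By the first assertion, $\pa V$ is a single plane. Hence $\pa W$ is connected and $\pi_1(\pa W)\cong\Gamma$. This contradicts~\eqref{e:half}, since $\pa W$ has positive genus.
\end{proof}

By a theorem of Long and Niblo~\cite{LN}, the fundamental group of an incompressible boundary component of a compact orientable irreducible three-manifold is an intersection of subgroups of finite index. Together with Claim~\ref{clm:per}, this gives a finite regular cover $W'\to W$ in which every component of $\pa W$ has at least three preimage components. These all have the same genus. By~\eqref{e:half}, every component $\Sigma'$ of $\pa W'$ satisfies
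\[
\dim H_1(W';\Q)\geq3\operatorname{genus}(\Sigma')>\dim H_1(\Sigma';\Q).
\]
However, by Claim~\ref{clm:per}, every loop in $W'$ is freely homotopic into $\pa W'$. Thus $H_1(W';\Q)$ is the union of the images of the finitely many spaces $H_1(\Sigma';\Q)$. A rational vector space is not a finite union of proper subspaces. This contradiction proves (A). \qed

\subsection{Proof of Theorem~\ref{thm:3}}
Suppose that there are finitely many geometrically distinct closed geodesics. After discarding some of the balls, we may assume that all of them lie in the interior of $W:=W_1$. Cut a closed geodesic into $p$ segments shorter than the injectivity radius on $W$. The Hessian is positive definite on vector fields vanishing at the cut points, so $m^*\leq np$. Hence there is $C>0$ such that
\begin{equation}\label{e:lin}
m^*(\ga)\leq C\operatorname{length}(\ga)
\end{equation}
for every closed geodesic $\ga$, iterates included.

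We use coefficients in $\Z_2$. Let $u:S^{n-2}\to\Om S^{n-1}$ be a smooth family of loops representing a generator of $\pi_{n-2}(\Om S^{n-1})$, and let $b$ bound their speeds. The Pontryagin ring of $\Om S^{n-1}$ is the polynomial ring on $[u]$. The mod $2$ Serre spectral sequence of $\La S^{n-1}\to S^{n-1}$ collapses, as follows from the computation in~\cite{Zi}. Thus $[u]^m$ is non-zero in $H_{m(n-2)}(\La S^{n-1},S^{n-1})$ for all $m\geq1$.

Choose $j$ so large that $\phi:S^{n-1}\to\pa W_j$ has Lipschitz constant $\delta$ with $Cb\delta<n-2$. The map $\phi$ is a homotopy equivalence from $S^{n-1}$ to $E=M\setminus\Int W$. Since $M$ is contractible, $\phi\circ u$ extends to a family $v:D^{n-1}\to\Om M$ with speeds bounded by some $b'$. In the spirit of Bangert and Klingenberg~\cite{BK}, we let only one factor of a long product pass through the core. Define
\begin{gather*}
F_m:D^{n-1}\times(S^{n-2})^{m-1}\to\La M,\\
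F_m(z_1,\dots,z_m)=v(z_1)*\phi u(z_2)*\dots*\phi u(z_m).
\end{gather*}
Allot time to the factors in proportion to $b',b\delta,\dots,b\delta$. Then all the loops have speed at most $L_m:=b'+(m-1)b\delta$.

The boundary of $F_m$ lies in $\La E$ and represents $\phi_*[u]^m$. By~\eqref{e:exc}, this class is non-zero in $H_*(\A,M)$. Hence $F_m$ represents a non-zero class in $H_{m(n-2)+1}(\La M,\A)$. Proposition~\ref{prop:index} and~\eqref{e:lin} now give
\[
m(n-2)+1\leq Cb'+(m-1)Cb\delta\qquad\forall m\geq1.
\]
This is false for large $m$. \qed

\section{Appendix: the proof of Lemma~\ref{lem:loop}}

We use two consequences of the Serre spectral sequence over a simply connected base.
\begin{itemize}
\item[(a)] If $T\to Z$ is a fibration with connected fiber, then $H_i(T,T|_{Z'})=0$ for $i<m$, and the projection induces $H_m(T,T|_{Z'})\cong H_m(Z,Z')$.
\item[(b)] For a pair of fibrations over $Z'$, the homology of the pair of fibers and that of the pair of total spaces begin in the same degree. In that degree the inclusion is an isomorphism.
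\end{itemize}

Let $\mathcal PZ$ and $\mathcal PZ'$ be the based path spaces, which are contractible. By (a), the reduced homology of $\mathcal PZ|_{Z'}$ begins in degree $m-1$. So does the homology of $(\mathcal PZ|_{Z'},\mathcal PZ')$. This is a pair of fibrations over $Z'$ with fibers $(\Om Z,\Om Z')$. By (b), $H_*(\Om Z,\Om Z')$ begins in degree $m-1$.

Next, regard $\La Z$ as a fibration over $Z$ by evaluation at $0$. Applying (b) to $(\La Z|_{Z'},\La Z')$ gives
\[
H_{m-1}(\Om Z,\Om Z')\cong H_{m-1}(\La Z|_{Z'},\La Z').
\]
Consider the exact sequence
\[
H_m(\La Z,\La Z|_{Z'})\xrightarrow{\ \pa\ }H_{m-1}(\La Z|_{Z'},\La Z')\longrightarrow H_{m-1}(\La Z,\La Z').
\]
By (a), every class in the first group is represented by a chain of constant loops. The boundary of such a chain lies in $Z'\subset\La Z'$. So $\pa=0$, and the second map is injective. \qed

\end{document}
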